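\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Comment}[section]
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bPhi}{\bar\Phi}

\title{Relative Gaussian Approximation for the Location of a Maximum
and the Leader of the Prime Number Race}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assume the generalized Riemann hypothesis and the linear independence
hypothesis. We prove that in a race between the primes in any $n$ reduced
residue classes modulo $q$, each class leads with logarithmic density
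$(1+o(1))/n$, uniformly for $2\le n\le\varphi(q)$. This answers a question of
Harper and Lamzouri, who obtained the range $n=o(\varphi(q)^{1/32})$. Our
formula is accurate enough to detect Chebyshev's bias: every quadratic
nonresidue leads more often than every residue once $n\ge q^{1/2+\eps}$, and
the exponent $1/2$ cannot be lowered. We also find the asymptotic density of
each outcome for the first $k$ places, with $k$ fixed, and show that the rarest
ordering of all $\varphi(q)$ classes has density $(\varphi(q)!)^{-3/2+o(1)}$.
The main tool is a Gaussian approximation, with relative error, for the location
of the largest coordinates of a sum of independent high-dimensional vectors. It
builds on the stability property of smooth maxima used by Chernozhukov,
Chetverikov and Kato.

\medskip\noindent
\emph{AMS subject classifications.} 11N13, 60F05, 60G70.\\
\emph{Keywords.} Prime number race, Chebyshev's bias, smooth maximum,
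Slepian interpolation, high dimensionality.
\end{abstract}

\section{Introduction}

Let $q\ge3$, let $N:=\varphi(q)$, and let $a_1,\dots,a_n$ be distinct reduced
residue classes modulo $q$, where $2\le n\le N$. Write $\pi(x;q,a)$ for the
number of primes up to $x$ in the class $a$. For $1\le k\le n$, let
$\delta_k=\delta_k(q;a_1,\dots,a_n)$ be the logarithmic density of the set of
$x$ for which
\[
\pi(x;q,a_1)>\dots>\pi(x;q,a_k)>\max_{j>k}\pi(x;q,a_j).
\]
Thus $\delta_1$ is the proportion of time during which $a_1$ leads the race.
Knapowski and Tur\'an \cite{KT} asked whether every class takes the lead, and
every ordering occurs, infinitely often. Rubinstein and Sarnak \cite{RS} proved
that all the densities $\delta_k$ exist and are positive under two hypotheses.
One is the generalized Riemann hypothesis (GRH). The other (LI) says that the
nonnegative ordinates of the nontrivial zeros of primitive Dirichlet
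$L$-functions are linearly independent over $\mathbb{Q}$. These hypotheses are
the standard setting of the subject, and all our statements about primes assume
them.

Harper and Lamzouri \cite[Question Q3]{HL} asked whether, as $q\to\infty$, each
contestant has the same chance $1/n$ of leading. They proved that
\[
n\delta_1=1+O\bigl(n^4N^{-1/8}+(n\log q)^{-12/25}\bigr)
\qquad (n\le N^{1/32}),
\]
which gives a positive answer for $n=o(N^{1/32})$. To our knowledge this range
has not been extended. Fairness cannot be taken for granted in large races.
Complete orderings are asymptotically equally likely for
$n=o(\log q/(\log\log q)^4)$ \cite{La12,HL}, but they can be extremely biased
once $n/\log q\to\infty$ \cite{FHL}. The first two places can already be biased
when $n$ is a small power of $q$ \cite{HL}.

Our \emph{first} main result is probabilistic. It compares the probability that
given coordinates of a sum of independent vectors are the largest ones with the
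same probability for a Gaussian vector. The error is small \emph{relative} to
that probability, and it depends on the dimension only through a power of its
logarithm. This is what the race requires. The event that $a_1$ leads has
probability about $1/n$, so even an additive error of order $N^{-1/2}$, as in
the nearly optimal high-dimensional central limit theorems \cite{Lopes,CCKoike},
would say nothing for $n>\sqrt N$.

Our \emph{second} main result answers the question of Harper and Lamzouri:
\begin{equation}\label{eq:fair}
n\delta_1=1+O(1/\log q)\qquad\text{uniformly for }2\le n\le\varphi(q)
\end{equation}
and for all choices of the classes. The full statement,
Theorem~\ref{thm:leader}, has a secondary term and a much smaller error for
large $n$. For instance, in the race between all $N$ classes,
\begin{equation}\label{eq:full}
N\delta_1=1-(1+o(1))\,c_q(a_1)\sqrt{2/N},\qquad
c_q(a):=\#\{b\bmod q:b^2\equiv a\}-1 .
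\end{equation}
Here $c_q(a)=-1$ for nonresidues and $c_q(a)\ge1$ for residues, so the
secondary term is Chebyshev's bias. This bias decides races with two contestants
\cite{RS,FiM}. For fixed $n\ge3$ it can be outweighed by correlations between
the classes \cite{FeM,La13}. We show that it takes over again when $n$ passes
$q^{1/2+o(1)}$.

Our \emph{third} main result gives the asymptotics of $\delta_k$ for fixed $k$
and all $n\le N$. For $k\ge2$ an asymptotic formula was known only when
$\log n=o(\log q)$ \cite{HL}. As an example, in the race between all classes,
the outcome ``$a$ first, $-a$ second'' has asymptotically one quarter of its
fair share. We complement this by finding the exponents of the largest and the
smallest density among the $N!$ complete orderings.

The central idea comes from Chernozhukov, Chetverikov and Kato \cite{CCK}. They
replace a maximum by $\beta^{-1}\log\sum_je^{\beta z_j}$ and bound its
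derivatives by products of the weights
$\pi_j(z)=e^{\beta z_j}/\sum_le^{\beta z_l}$. These weights change by a bounded
factor when $z$ moves by $1/\beta$ in the supremum norm
\cite[Lemma A.6]{CCK}. Hence a summand that was left out in a Taylor expansion
can be put back at the cost of a constant. They sum over $j$ and obtain an
additive error. We keep a single weight instead. The error of each replacement
is then a small multiple of the very quantity being estimated, and the errors
accumulate multiplicatively.

The weight we use is the analogue of $\pi_1$ for Gaussian smoothing. Additive
derivative bounds for this smoothing go back to Bentkus \cite{Bentkus}. We let
the summands that have already been replaced provide the smoothing, as in Lopes
\cite{Lopes}. In the prime number race this costs very little, provided that the
zeros are replaced from the top down. A Lindeberg argument was applied to prime
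races earlier by Ford, Harper and Lamzouri \cite{FHL}, and our treatment of the
Gaussian race refines a conditioning argument of \cite{HL}.

\subsection{Organization of the paper}
Section~\ref{sec:gar} contains the relative Gaussian approximation, and
Section~\ref{sec:gauss} treats races between weakly correlated Gaussian
variables. Sections~\ref{sec:leader} and~\ref{sec:places} apply these results to
primes. Auxiliary lemmas are collected in Appendix~\ref{app:prelim}, and the
remaining proofs are in Appendices~\ref{app:gar}--\ref{app:places}.

\subsection{Notation}
We put $\ell_n:=1+\log n$ and
\[
\cC_k:=\{z\in\R^n:z_1>\dots>z_k>\max_{j>k}z_j\}.
\]
This open convex cone is invariant under translation by multiples of
$\one=(1,\dots,1)$. The Euclidean and supremum norms are $|\cdot|$ and
$\|\cdot\|_\infty$, and $\partial_w$ is the derivative along the vector $w$.
Throughout, $G$ is a standard Gaussian vector in $\R^n$ and
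$e_n:=\E\max_jG_j$, so that $e_n\sim\sqrt{2\log n}$. The standard normal density
and distribution function are $\phi$ and $\Phi$, and $\bPhi:=1-\Phi$. We often
use the bound $\phi(u)\le(1+|u|)\bPhi(u)$. The letters $c,C$ denote positive
constants, and $a\ll b$ means $|a|\le Cb$. Constants are absolute unless a
dependence is stated.

\section{Relative Gaussian Approximation for the Location of a Maximum}
\label{sec:gar}

Let $x_1,x_2,\dots$ be independent symmetric random vectors in $\R^n$. Let
$y_1,y_2,\dots$ be independent centered Gaussian vectors, independent of the
$x_i$, such that $y_i$ has the covariance matrix of $x_i$. For $m\in\R^n$ put
\[
X:=m+\sum_{i\ge1}x_i,\qquad Y:=m+\sum_{i\ge1}y_i .
\]
We assume that there are positive numbers $b_i$ and $\sigma_i$, with
$\sum_ib_i^2<\infty$, such that for every $i$:
\begin{itemize}
\item[(S.1)] $\E\exp(\|x_i\|_\infty/b_i)\le2$ and
$\E\exp(\|y_i\|_\infty/b_i)\le2$;
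\item[(S.2)] $\sum_{l>i}\E(v\cdot x_l)^2\ge\sigma_i^2|v|^2$ for all
$v\in\one^\perp$.
\end{itemize}
The approximation rests on the following lemma.

\begin{lemma}[Stability of the Smoothed Indicator]\label{lem:stab}
Let $L\ge k$, $\beta:=L\sqrt{\ell_n}$ and
$H(z):=\P(z+G\in\cC_k)+e^{-L}$. There is an absolute constant $C_0$ such that
for all $z,w\in\R^n$ and $1\le r\le4$,
\[
|\partial_w^rH(z)|\le C_0(\beta\|w\|_\infty)^rH(z),\qquad
H(z+w)\le e^{C_0\beta\|w\|_\infty}H(z).
\]
\end{lemma}

\begin{theorem}[\textbf{Main Result 1: Relative Gaussian Approximation}]
\label{thm:gar}
Suppose that (S.1) and (S.2) hold. Let $1\le k\le n$, $L\ge k$ and
$\eta:=L^4\ell_n^2\sum_i(b_i/\sigma_i)^4$. There are absolute constants $c,C$
such that if $\eta\le c$, then
\[
|\P(X\in\cC_k)-\P(Y\in\cC_k)|\le C\eta\,\{\P(Y\in\cC_k)+e^{-L}\}.
\]
\end{theorem}

\begin{remark}[Relation to the smooth maximum]
The weight $\pi_1(z)$ of \cite{CCK} equals $\P(z+\beta^{-1}G'\in\cC_1)$, where
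$G'$ has independent standard Gumbel coordinates. It satisfies both inequalities
of Lemma~\ref{lem:stab}. The lemma says that Gaussian noise has the same effect,
once the constant $e^{-L}$ is added. Its advantage is that, by (S.2), it is
already present in each intermediate sum of the replacement argument. Thus
smoothing introduces no error.
\end{remark}

\section{Races between Weakly Correlated Gaussian Variables}\label{sec:gauss}

Let $Y\sim\mathcal N(m,R)$, where $R=(r_{ij})$ is a possibly singular
$n\times n$ correlation matrix, and write $p_k(m,R):=\P(Y\in\cC_k)$. We impose
the following condition, in which $A\ge1$ is a constant.
\begin{itemize}
\item[(G)] $|r_{ij}|\le\min\{1/6,A/\ell_n\}$ for $i\ne j$;
\ $\sum_{j\ne i}|r_{ij}|\le A\ell_n$ for all $i$; \ and
$\|m\|_\infty\le\ell_n^{-3/2}$.
\end{itemize}
Constants in this section may depend on $A$.

\begin{lemma}[Comparison of Gaussian Races]\label{lem:comp}
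If $(m,R)$ and $(m,R')$ satisfy (G), then
\[
|p_1(m,R)-p_1(m,R')|\ll\frac{\ell_n^4}{n^2}\max_i\sum_j|r_{ij}-r'_{ij}|.
\]
\end{lemma}

\begin{theorem}[The Gaussian Leader]\label{thm:gleader}
Under (G), with $\bar m:=n^{-1}\sum_jm_j$,
\[
np_1(m,R)=1+\frac{ne_n}{n-1}(m_1-\bar m)
+O\Bigl(\ell_n^3\|m\|_\infty^2+\frac{\ell_n^4}{n}\max_i\sum_{j\ne i}|r_{ij}|\Bigr).
\]
In particular, $p_1(m,R)\ll1/n$.
\end{theorem}

\begin{theorem}[The First $k$ Gaussian Places]\label{thm:gplaces}
Fix $k$ and $A$. As $n\to\infty$, uniformly under (G),
\[
p_k(m,R)=(1+o(1))\,n^{-k}\exp\Bigl(2\log n\sum_{i<j\le k}r_{ij}\Bigr).
\]
\end{theorem}

\begin{remark}[Earlier bound]
For $m=0$, Theorem~\ref{thm:gleader} is close to \cite[Theorem 1.5]{HL}. That
result needs no bound on the row sums, but it loses a factor $n^{0.01}$ where we
lose $\ell_n^4$, and it has an additional error $n^{-100}$.
\end{remark}

\section{Application: The Leader of the Prime Number Race}\label{sec:leader}

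From now on we assume GRH and LI, and $q$ is large. List the zeros
$\rho_i=\frac12+\mathrm i\gamma_i$ with $\gamma_i>0$ of all the functions
$L(s,\chi)$, $\chi\ne\chi_0\bmod q$, in order of increasing height. Let $\chi_i$
be the character belonging to $\rho_i$, and let $U_1,U_2,\dots$ be independent
and uniform on the unit circle. Put $V:=2\sum_i|\rho_i|^{-2}$, which satisfies
$V\sim N\log q$, and
\begin{equation}\label{eq:model}
m:=\Bigl(-\frac{c_q(a_j)}{\sqrt V}\Bigr)_{j\le n},\qquad
x_i:=\Bigl(\frac{2\,\mathrm{Re}(\chi_i(a_j)U_i)}{\sqrt V\,|\rho_i|}\Bigr)_{j\le n},
\qquad X:=m+\sum_ix_i .
\end{equation}
By \cite{RS} (see \cite[Section 2]{HL}),
\[
\delta_k=\P(X\in\cC_k).
\]
The coordinates of $X$ have variance one, and their correlation matrix is
$R=(r(a_j,a_l))_{j,l\le n}$, where
\[
r(a,b):=\frac2V\sum_i\frac{\mathrm{Re}\,\chi_i(a/b)}{|\rho_i|^2}.
\]
Theorem~\ref{thm:gar} reduces the race to a Gaussian one, for every number of
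contestants.

\begin{corollary}[Gaussian Approximation in the Prime Number Race]\label{cor:gar}
If $1\le k\le n\le N$ and $k^4(\log q)^7\le cN$, then
\[
|\delta_k-p_k(m,R)|\ll\frac{k^4(\log q)^7}{N}\,\{p_k(m,R)+q^{-2k}\}.
\]
\end{corollary}

\begin{theorem}[\textbf{Main Result 2: The Leader}]\label{thm:leader}
Assume GRH and LI, and let $\eps>0$. Uniformly for $2\le n\le\varphi(q)$ and all
distinct reduced classes $a_1,\dots,a_n$,
\[
n\delta_1=1-\frac{ne_n}{n-1}\cdot\frac{c_q(a_1)-\bar c}{\sqrt V}
+O_\eps\Bigl(\frac{\ell_n^5}{n+\sqrt n\log q}+q^{-1+\eps}\Bigr),
\]
where $\bar c:=n^{-1}\sum_jc_q(a_j)$. In particular, \eqref{eq:fair} and
\eqref{eq:full} hold.
\end{theorem}

We say that one contestant leads more often than another if the density of the
set on which it is first is strictly larger.

\begin{corollary}[The Return of Chebyshev's Bias]\label{cor:bias}
Assume GRH and LI. Let $\eps>0$ and let $q$ be large in terms of $\eps$.
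\begin{itemize}
\item[(i)] In every race with $n\ge\sqrt q\,(\log q)^6$ contestants, each
nonresidue leads more often than each residue.
\item[(ii)] For every $3\le n\le q^{1/2-\eps}$ there is a race with $n$
contestants in which some residue leads more often than some nonresidue.
\end{itemize}
\end{corollary}

\begin{remark}[Sharpness]
Theorem~\ref{thm:leader} gives
$|n\delta_1-1|\le q^{o(1)}(n^{-1}+q^{-1/2})$. Both terms are needed. The proof
of Corollary~\ref{cor:bias} exhibits deviations $\gg q^{-1/2}$ in case (i) and
$\gg1/(n\log q)$ in case (ii). We do not locate the transition within the
window $n=q^{1/2+o(1)}$.
\end{remark}

\section{Application: The First Places and Complete Orderings}\label{sec:places}

The correlations $r(a,b)$ are $O(1/\log q)$, while the leading coordinates of
$X$ have size about $\sqrt{2\log n}$. When $n$ is a power of $q$, the
correlations among the leaders therefore affect the main term.

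\begin{theorem}[\textbf{Main Result 3: The First $k$ Places}]\label{thm:places}
Assume GRH and LI, and fix $k\ge2$. As $q\to\infty$, uniformly for
$k\le n\le\varphi(q)$ and all distinct reduced classes $a_1,\dots,a_n$,
\[
\delta_k=(1+o(1))\frac{(n-k)!}{n!}
\exp\Bigl(2\log n\sum_{i<j\le k}r(a_i,a_j)\Bigr).
\]
In particular, if $a_2=-a_1$ and $n=q^{\theta+o(1)}$, then
$n(n-1)\delta_2\to4^{-\theta}$.
\end{theorem}

Complete orderings of all the classes behave differently. The next result is
proved by a volume argument that does not use Theorem~\ref{thm:gar}.

\begin{theorem}[The Commonest and the Rarest Ordering]\label{thm:all}
Assume GRH and LI, and let $n=N$. Over the $N!$ orderings of the reduced
classes,
\[
\max\delta_N=(N!)^{-1}e^{O(N\log\log q)},\qquad
\min\delta_N=(N!)^{-3/2}e^{O(N\log\log q)}.
\]
\end{theorem}

\begin{remark}[Limits of the Gaussian model]
For $n=N$ the eigenvalues of $R$ on $\one^\perp$ lie between $c/\log q$ and
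$C$, by \eqref{eq:tailvar} below with $T=0$, and $|m|^2\le q^{o(1)}$. So the
density of $Y$ on $\one^\perp$ is at least $e^{-CN}$ on the centered ball of
radius $\sqrt{N/\log q}$. Every ordering thus has Gaussian probability at least
$(N!)^{-1}e^{-CN\log\log q}$. By Theorem~\ref{thm:all}, a relative Gaussian
approximation cannot hold for all $k$.
\end{remark}

\appendix

\section{Preliminaries}\label{app:prelim}

\subsection{Two Gaussian inequalities}

\begin{lemma}[Decoupling and Normal Comparison]\label{lem:known}
Let $\xi$ be a centered Gaussian vector with unit variances and correlation
matrix $(s_{jl})$, and let $v_j\in\R$.
\begin{itemize}
\item[(a)] If $(s_{jl})\preceq pI$, then
$\P(\xi_j\le v_j\ \forall j)\le\prod_j\Phi(v_j)^{1/p}$.
\item[(b)] If $|s_{jl}|\le1/2$ for $j\ne l$, then
\[
\Bigl|\P(\xi_j\le v_j\ \forall j)-\prod_j\Phi(v_j)\Bigr|
\le\sum_{j<l}|s_{jl}|\exp\Bigl(-\frac{v_j^2+v_l^2}{2(1+|s_{jl}|)}\Bigr).
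\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is \cite[Theorem 1]{CDP} applied to indicators of half-lines. Part (b)
follows from \cite[Theorem 4.2.1]{LLR}.
\end{proof}

\subsection{Conditioning on a few coordinates}

For $Y\sim\mathcal N(m,R)$ and $J\subset\{1,\dots,n\}$, let $f_J$ be the density
of $Y_J$, and put
\[
Q_J(t,u):=\P(Y_l\le u\text{ for all }l\notin J\mid Y_J=t).
\]

\begin{lemma}[Conditional Estimates]\label{lem:cond}
Suppose that (G) holds, $|J|=d$ and $d\max_{i\ne j}|r_{ij}|\le1/2$. Let
$\|t\|_\infty\le K\sqrt{\ell_n}$, $|u|\le K\sqrt{\ell_n}$ and
$\lambda:=n\bPhi(u)$. Then, with constants depending only on $A,d,K$:
\begin{itemize}
\item[(a)] $f_J(t)=\prod_{j\in J}\phi(t_j)\cdot
\exp\bigl(\sum_{i<j,\ i,j\in J}r_{ij}t_it_j+O(1/\ell_n)\bigr)$, and the exponent
is $O(1)$;
\item[(b)] $Q_J(t,u)\le C\exp(-c\lambda/\ell_n)$;
\item[(c)] if $n$ is large and $\lambda\le\ell_n^3$, then
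$Q_J(t,u)=\exp\bigl(-\lambda(1+O(1/\ell_n))\bigr)+O(\ell_n^8/n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\ell=\ell_n$. The operator norm of $R_J-I$ is at most $1/2$ and is
$O(1/\ell)$. Hence $R_J^{-1}=I-(R_J-I)+O(\ell^{-2})$ and
$\log\det R_J=O(\ell^{-2})$. The mean changes the exponent of the density by
$O(\|m\|_\infty\sqrt\ell)=O(1/\ell)$. This proves (a).

For $l\notin J$ put $\tau_l:=\sum_{j\in J}|r_{lj}|$. Then $\tau_l\ll1/\ell$ and
$\sum_l\tau_l\ll\ell$. Given $Y_J=t$, the variable $Y_l$ has mean
$O(\ell^{-3/2}+\tau_l\sqrt\ell)$. Its variance is $1-O(\tau_l^2)$ and is at
least $1/2$. After standardizing $Y_l$, the level $u$ becomes
$v_l=u+O(\ell^{-3/2}+\tau_l\sqrt\ell)$. Since $|(\log\bPhi)'(v)|\le1+|v|$,
\begin{equation}\label{eq:tails}
\bPhi(v_l)=\bPhi(u)\exp\bigl(O(1/\ell+\tau_l\ell)\bigr)\asymp\bPhi(u).
\end{equation}
The conditional covariance matrix is at most $R_{J^c}\preceq(1+A\ell)I$, so the
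conditional correlation matrix $(s_{ll'})$ is at most $2(1+A\ell)I$.
Lemma~\ref{lem:known}(a) and \eqref{eq:tails} give (b).

For (c), \eqref{eq:tails} yields
\[
\sum_l\bPhi(v_l)=\lambda\bigl(1+O(1/\ell+\ell^2/n)\bigr),\qquad
\sum_l\bPhi(v_l)^2\ll\ell^6/n.
\]
So $\prod_l\Phi(v_l)$ has the form claimed for $Q_J$. Next,
$|s_{ll'}|\ll|r_{ll'}|+\tau_l\tau_{l'}\ll1/\ell$ for $l\ne l'$, and these
numbers sum to $O(n\ell)$. As $v_l^2=u^2+O(1)$, each exponential in
Lemma~\ref{lem:known}(b) is $\ll e^{-u^2}\ll\ell\,\bPhi(u)^2\le\ell^7/n^2$. The
total error is $O(\ell^8/n)$.
\end{proof}

\subsection{Arithmetic estimates}

If $\chi\ne\chi_0$ has conductor $q^*$ and $T\ge2$, the number of nontrivial
zeros of $L(s,\chi)$ with $|\gamma|\le T$ is
\begin{equation}\label{eq:RvM}
\frac T\pi\log\frac{q^*T}{2\pi e}+O(\log(q^*T));
\end{equation}
see \cite[Chapter 16]{Dav}. In particular, the sum of $|\rho|^{-2}$ over these
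zeros, taken over all heights, is $\asymp\log q^*$.

\begin{lemma}[Means and Correlations]\label{lem:arith}
Assume GRH. Then:
\begin{itemize}
\item[(a)] $V\sim N\log q$ and $\|m\|_\infty\le q^{-1/2+o(1)}$;
\item[(b)] $r(a,b)\ll1/\log q$ for $a\ne b$, and $r(a,-a)\sim-\log2/\log q$;
\item[(c)] for any $n$ distinct reduced classes and any $i$,
$\ \sum_{j\ne i}|r(a_i,a_j)|\ll\ell_n\min\{1,\sqrt n/\log q\}$.
\end{itemize}
Consequently, for large $q$, (G) holds with an absolute constant $A$.
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from \cite[Lemmas 2.1 and 2.2]{HL}, the bound
$|c_q(a)|\le q^{o(1)}$, and the fact that $r(a,b)$ depends only on $a/b$. By
\cite[Lemma 3.1]{HL},
\[
\log q\sum_{j\ne i}|r(a_i,a_j)|\ll\ell_n^2+\sum_{j\ne i}
\frac{\Lambda(d_j)}{\varphi(d_j)},\qquad d_j:=\frac q{(q,a_i-a_j)},
\]
where $\Lambda$ is the von Mangoldt function. A divisor $d$ of $q$ occurs at
most $\varphi(d)$ times among the $d_j$. So the last sum is at most
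$\sum_{d\mid q}\Lambda(d)=\log q$. It is also $\ll\sqrt n\,\ell_n$: the terms
with $d_j\le\sqrt n$ contribute at most $\sum_{d\le\sqrt n}\Lambda(d)\ll\sqrt n$,
and every other term is $\ll\ell_n/\sqrt n$. Since
$\ell_n\ll\min\{\sqrt n,\log q\}$, part (c) follows.
\end{proof}

\section{Proofs for Section \ref{sec:gar}}\label{app:gar}

\subsection{Proof of Lemma \ref{lem:stab}}

\textbf{Step 1.} Let $h:=-\log\Phi$. We claim that
\begin{equation}\label{eq:h}
|h^{(r)}(u)|\ll(1+u_+)^rh(u)\qquad(u\in\R,\ 1\le r\le4).
\end{equation}
For $u\ge0$, differentiation gives $|h^{(r)}(u)|\ll(1+u)^{r-1}\phi(u)$, and
$\phi(u)\le(1+u)\bPhi(u)\le(1+u)h(u)$. For $u\le0$, write
\[
h(u)=-\log\phi(u)-\log\int_0^\infty e^{us-s^2/2}\,ds .
\]
The derivatives of the last logarithm are the cumulants of the law on
$[0,\infty)$ with density proportional to $e^{us-s^2/2}$. This law is
stochastically dominated by that of $|G_1|$, so its first four cumulants are
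bounded. Thus $|h^{(r)}(u)|\ll1+|u|$, while $h(u)\ge\log2+u^2/2$. This proves
\eqref{eq:h}.

For $u>2\sqrt{\ell_n}$ the right side of \eqref{eq:h} is
$\ll e^{-u^2/4}\le1/n$. Hence, for any list of at most $n$ real numbers $u_j$,
\begin{equation}\label{eq:hsum}
\sum_j|h^{(r)}(u_j)|\ll\ell_n^{r/2}\Bigl(1+\sum_jh(u_j)\Bigr).
\end{equation}

\textbf{Step 2.} Conditioning on the first $k$ coordinates of $z+G$ gives
\[
\P(z+G\in\cC_k)=(2\pi)^{-k/2}\int_{t_1>\dots>t_k}e^{-\Psi}\,dt,\qquad
\Psi:=\frac12\sum_{j\le k}(t_j-z_j)^2+\sum_{j>k}h(t_k-z_j).
\]
We differentiate in $z$. By \eqref{eq:hsum} and the inequality
$\sum_{j\le k}|t_j-z_j|\le k+\Psi$, we have
$|\partial_w^r\Psi|\ll(\sqrt{\ell_n}\|w\|_\infty)^r(k+\Psi)$ for $1\le r\le4$.
Since $k+\Psi\ge1$, the chain rule gives
\[
|\partial_w^re^{-\Psi}|\ll(\sqrt{\ell_n}\|w\|_\infty)^r(k+\Psi)^re^{-\Psi}.
\]
This bound also justifies differentiation under the integral.

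\textbf{Step 3.} Where $\Psi\le4L$, we have $(k+\Psi)^r\le(5L)^r$. Where
$\Psi>4L$, we have $(k+\Psi)^re^{-\Psi}\ll L^re^{-2L}e^{-\Psi/2}$. Moreover,
$(2\pi)^{-k/2}\int_{\R^k}e^{-\Psi/2}dt\le2^{k/2}\le e^L$. Therefore
\[
|\partial_w^rH(z)|\ll(\beta\|w\|_\infty)^r\{\P(z+G\in\cC_k)+e^{-L}\},
\]
which is the first assertion. The case $r=1$ says that
$|\partial_w\log H|\le C_0\beta\|w\|_\infty$, and integration gives the second.
\qed

\subsection{Proof of Theorem \ref{thm:gar}}

Let $H$ and $\beta$ be as in Lemma~\ref{lem:stab}, and put
$\theta_i:=\beta b_i/\sigma_i$, so that $\sum_i\theta_i^4=\eta$. If $c$ is small
enough, then $C_0\theta_i\le1/2$ for all $i$. For $i\ge0$ define
\[
Z_i:=m+\sum_{l\le i}x_l+\sum_{l>i}y_l,\qquad P_i:=\P(Z_i\in\cC_k)+e^{-L}.
\]
Then $Z_0=Y$, and $Z_i\to X$ in $L^2$.

\textbf{Step 1.} (Smoothing) Fix $i\ge1$. By (S.2), the projection of
$\sum_{l>i}y_l$ onto $\one^\perp$ has the law of the projection of
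$\sigma_iG+G'$, where $G'$ is a centered Gaussian vector. We take $G$ and $G'$
independent of each other and of everything else. Put
$S:=(m+\sum_{l<i}x_l+G')/\sigma_i$. As $\cC_k$ is invariant under positive
dilations and under translations along $\one$,
\[
P_i=\E H(S+x_i/\sigma_i),\qquad P_{i-1}=\E H(S+y_i/\sigma_i).
\]

\textbf{Step 2.} (Leaving one summand out and putting it back) Expand $H$ to
third order around $S$ in both expressions. The vectors $x_i$ and $y_i$ are
independent of $S$ and have the same moments up to order three, so the
polynomial terms have equal expectations. Let $s$ stand for $\|x_i\|_\infty/b_i$
or $\|y_i\|_\infty/b_i$. By both parts of Lemma~\ref{lem:stab}, the
corresponding remainder is at most $C_0\theta_i^4s^4e^{s/2}H(S)$ in absolute
value. Hence (S.1) gives
\[
|P_i-P_{i-1}|\ll\theta_i^4\,\E H(S).
\]
By stability again, $H(S+y_i/\sigma_i)\ge e^{-s/2}H(S)$ with
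$s=\|y_i\|_\infty/b_i$. Jensen's inequality and (S.1) give
$\E e^{-s/2}\ge2^{-1/2}$. Thus $\E H(S)\le\sqrt2\,P_{i-1}$, and so
$P_i=P_{i-1}(1+O(\theta_i^4))$. Multiplying these relations, we obtain,
uniformly in $i$ and $m$,
\begin{equation}\label{eq:Pi}
(1-C\eta)P_0\le P_i\le(1+C\eta)P_0 .
\end{equation}

\textbf{Step 3.} (Passing to the limit) Since $\cC_k$ is open,
$\P(X\in\cC_k)+e^{-L}\le\liminf_iP_i\le(1+C\eta)P_0$. For the lower bound, take
$v\in\cC_k$ and $\tau>0$. Then $\overline{\cC_k}+\tau v\subset\cC_k$. Applying
\eqref{eq:Pi} with $m-\tau v$ in place of $m$, we get
\[
\P(X\in\cC_k)+e^{-L}\ge\P(X-\tau v\in\overline{\cC_k})+e^{-L}
\ge(1-C\eta)\{\P(Y-\tau v\in\cC_k)+e^{-L}\}.
\]
As $\tau\downarrow0$, the last probability increases to $\P(Y\in\cC_k)$. \qed

\section{Proofs for Section \ref{sec:gauss}}

In this appendix $\ell=\ell_n$.

\subsection{Proof of Lemma \ref{lem:comp}}

Under (G), ties have probability zero, so $p_1$ is continuous in the correlation
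matrix. After mixing $R$ and $R'$ with a small multiple of $I$, we may assume
that both are nonsingular. All matrices on the segment between them satisfy (G).
Take $Y$ with any such matrix, and let $F(v):=\P(Y_j\le v_j\ \forall j)$. Then
$p_1=\int\partial_1F(u\one)\,du$. The derivative of a Gaussian density in
$r_{ij}$ is its mixed partial derivative in the coordinates $i$ and $j$
\cite{Plackett}. Hence
\begin{equation}\label{eq:plackett}
\frac{\partial p_1}{\partial r_{ij}}
=\int_\R\partial_1\partial_i\partial_jF(u\one)\,du\qquad(i<j).
\end{equation}

\textbf{Step 1.} Write $\partial_J:=\prod_{j\in J}\partial_j$, so that
$\partial_JF(u\one)=f_J(u\one)Q_J(u\one,u)\ge0$. We claim that for
$d=|J|\in\{2,3\}$,
\begin{equation}\label{eq:ties}
\int_\R(1+|u|)^{3-d}\,\partial_JF(u\one)\,du\ll\ell^{d+1}n^{-d}.
\end{equation}
Since $R_J\preceq\frac32I$ and $\|m\|_\infty\le1$, we have
$f_J(u\one)\ll e^{-u^2/2}$. So the range $|u|>3\sqrt\ell$ contributes
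$O(n^{-4})$. On the remaining range, Lemma~\ref{lem:cond}(a),(b) bound the
integrand by a constant times
$\ell\,\bPhi(u)^{d-1}e^{-cn\bPhi(u)/\ell}\phi(u)$. The substitution
$s=\bPhi(u)$ gives \eqref{eq:ties}. In particular,
$\partial p_1/\partial r_{ij}\ll\ell^4n^{-3}$ for $2\le i<j$.

\textbf{Step 2.} Let $J=\{1,j\}$. The function $\partial_JF(v)$ is the product
of $f_J(v_J)$ and a function of the differences $v_l-\E[Y_l\mid Y_J=v_J]$,
$l\notin J$. Therefore
\[
\partial_1\partial_JF=(\partial_1\log f_J)\,\partial_JF
-\sum_{l\notin J}\alpha_l\,\partial_{J\cup\{l\}}F,
\]
where $\alpha_l=O(1)$ is the coefficient of $Y_1$ in the regression of $Y_l$ on
$Y_J$. At $v=u\one$ we have $\partial_1\log f_J\ll1+|u|$. By \eqref{eq:plackett}
and \eqref{eq:ties}, $\partial p_1/\partial r_{1j}\ll\ell^4n^{-2}$.

Finally, let $D:=\max_i\sum_j|r_{ij}-r'_{ij}|$. Integrating along the segment
from $R$ to $R'$, we find that the pairs containing $1$ contribute
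$O(D\ell^4n^{-2})$ and the other pairs contribute $O(nD\ell^4n^{-3})$. \qed

\subsection{Proof of Theorem \ref{thm:gleader}}

By Lemma~\ref{lem:comp} with $R'=I$, it suffices to treat $R=I$. Take $k=1$ and
$L=\ell$ in Lemma~\ref{lem:stab}. Then $H(m)=p_1(m,I)+e^{-\ell}$,
$\beta=\ell^{3/2}$, $p_1(0,I)=1/n$ and $H(0)\le2/n$. We have
\[
\partial_1H(0)=\E[G_1\,1\{G\in\cC_1\}]=e_n/n .
\]
Symmetry and invariance along $\one$ give $\partial_jH(0)=-e_n/(n(n-1))$ for
$j\ge2$. Thus $\partial_mH(0)=e_n(m_1-\bar m)/(n-1)$. As
$\beta\|m\|_\infty\le1$, Lemma~\ref{lem:stab} bounds the second-order Taylor
remainder by $C\ell^3\|m\|_\infty^2/n$. \qed

\subsection{Proof of Theorem \ref{thm:gplaces}}

It is enough to consider an arbitrary sequence of pairs $(m,R)$ satisfying (G),
with $n\to\infty$. Let $J=\{1,\dots,k\}$ and
$\Gamma:=\exp(2\log n\sum_{i<j\le k}r_{ij})$. By (G), $\Gamma\asymp1$, and
Lemma~\ref{lem:cond} applies for large $n$. With $\lambda_j=n\bPhi(t_j)$,
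\[
n^kp_k(m,R)=\int_{0<\lambda_1<\dots<\lambda_k<n}
\frac{f_J(t)}{\prod_j\phi(t_j)}\,Q_J(t,t_k)\,d\lambda .
\]
Put $K:=2\sqrt k+1$. The region $\|t\|_\infty>K\sqrt\ell$ contributes at most
$n^k\,\P(\|Y_J\|_\infty>K\sqrt\ell)\le2kn^ke^{-2k\ell}=o(1)$, and we discard it.
Elsewhere the fraction is bounded, by Lemma~\ref{lem:cond}(a). By part (b), the
region $\lambda_k>\ell^3$ contributes $O(n^ke^{-c\ell^2})=o(1)$. On what is
left, part (c) lets us replace $Q_J$ by $\exp(-\lambda_k(1+O(1/\ell)))$, with
total error $O(\ell^{3k+8}/n)$.

For fixed $\lambda$ we have $t_j\sim\sqrt{2\log n}$. By part (a), the fraction
is then $(1+o(1))\Gamma$. The integrand is dominated by $Ce^{-\lambda_k/2}$, so
\[
\frac{n^kp_k(m,R)}{\Gamma}\to
\int_{0<\lambda_1<\dots<\lambda_k}e^{-\lambda_k}\,d\lambda=1 .
\]
This completes the proof. \qed

\section{Proofs for Section \ref{sec:leader}}

\subsection{Proof of Corollary \ref{cor:gar}}

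The Gaussian counterpart $y_i$ of $x_i$ is obtained from \eqref{eq:model} by
replacing $U_i$ with a standard complex Gaussian variable. Hence (S.1) holds
with $b_i=C/(\sqrt V|\rho_i|)$, and $\sum_ib_i^2<\infty$.

To verify (S.2), let $v\in\one^\perp$ and $\hat v(\chi):=\sum_jv_j\chi(a_j)$.
Then $\hat v(\chi_0)=0$, so orthogonality gives
$\sum_{\chi\ne\chi_0}|\hat v(\chi)|^2=N|v|^2$. Also
$\E(v\cdot x_l)^2=2|\hat v(\chi_l)|^2/(V|\rho_l|^2)$. We have
$|\hat v(\bar\chi)|=|\hat v(\chi)|$, and the zeros of $L(s,\bar\chi)$ are the
conjugates of those of $L(s,\chi)$. Therefore, for $T\ge0$,
\begin{equation}\label{eq:tailvar}
\sum_{\gamma_l>T}\E(v\cdot x_l)^2=\frac1V\sum_{\chi\ne\chi_0}|\hat v(\chi)|^2
\sum_{|\gamma|>T}\frac1{|\rho|^2},
\end{equation}
where the inner sum is over the nontrivial zeros $\rho=\frac12+\mathrm i\gamma$
of $L(s,\chi)$. By \eqref{eq:RvM} there is an absolute $T_0$ such that, for
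$T\ge T_0$, at least $T$ of these zeros satisfy $T<|\gamma|\le2T$. So the inner
sum is at least $c/(1+T)$ for every $T\ge0$ and every $\chi\ne\chi_0$, whatever
its conductor. Taking $T=\gamma_i$, we obtain (S.2) with
$\sigma_i^2=cN/(V|\rho_i|)$. It follows that
\[
\sum_i\Bigl(\frac{b_i}{\sigma_i}\Bigr)^4\ll\frac1{N^2}\sum_i\frac1{|\rho_i|^2}
=\frac V{2N^2}\ll\frac{\log q}N .
\]
Now apply Theorem~\ref{thm:gar} with $L=2k\log q$. \qed

\subsection{Proof of Theorem \ref{thm:leader}}

By Lemma~\ref{lem:arith}, Theorem~\ref{thm:gleader} applies, and its error term
is
\[
\ll q^{-1+o(1)}+\frac{\ell_n^5}n\min\Bigl\{1,\frac{\sqrt n}{\log q}\Bigr\}
\ll q^{-1+o(1)}+\frac{\ell_n^5}{n+\sqrt n\log q}.
\]
Since $p_1(m,R)\ll1/n$, Corollary~\ref{cor:gar} with $k=1$ gives
\begin{equation}\label{eq:transfer}
n\delta_1=np_1(m,R)+O\bigl((\log q)^7/N\bigr).
\end{equation}
As $N=q^{1-o(1)}$, the formula follows. Its secondary term is at most
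$q^{-1/2+o(1)}$ in absolute value, and $\ell_n^5\ll\sqrt n$. This gives
\eqref{eq:fair}. For $n=N$ we have $\bar c=0$, $e_N/\sqrt V\sim\sqrt{2/N}$ and
$|c_q(a_1)|\ge1$. This gives \eqref{eq:full}. \qed

\subsection{Proof of Corollary \ref{cor:bias}}

(i) The value of $c_q$ at a residue exceeds its value at a nonresidue by at
least $2$. For $n\ge\sqrt q(\log q)^6$, the secondary terms in
Theorem~\ref{thm:leader} therefore differ by at least $cq^{-1/2}$ in favor of
the nonresidue. The error terms are $O(q^{-1/2}/\log q)$.

(ii) \textbf{Step 1.} (Choice of the classes) Let $a_1=1$ and $a_2=-1$. Choose
$a_3,\dots,a_n$ in turn among the unused nonresidues, of which there are always
at least $N/4$, so as to minimize $\sum_{i<j}|r(a_i,a_j)|$ at step $j$. By
Lemma~\ref{lem:arith}(c) applied to all $N$ classes, the average of this sum
over the candidates is $\ll n\log q/N$. Let $R_s$ be the correlation matrix
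whose only nonzero off-diagonal entries are $r_{12}=r_{21}=s$, and put
$s_0:=r(1,-1)\sim-\log2/\log q$. The absolute values of the entries of
$R-R_{s_0}$ then sum to $O(n^2\log q/N)$, which is at most $q^{-\eps}$.

Let $\delta^{(j)}$ be the density with which $a_j$ leads. Let $P_j(s)$ be the
probability that the $j$th coordinate of an $\mathcal N(0,R_s)$ vector is the
largest. We have $R_{s_0}\succeq I/2$. Hence the second inequality of
Lemma~\ref{lem:stab}, with $k=1$ and $L=\ell_n$, shows that adding the mean $m$
changes $nP_j(s_0)$ by $O(\ell_n^{3/2}\|m\|_\infty)$. Combining this with
\eqref{eq:transfer} and Lemma~\ref{lem:comp}, we get, for every $j$,
\begin{equation}\label{eq:onepair}
n\delta^{(j)}=nP_j(s_0)+O\Bigl(\frac{\ell_n^4q^{-\eps}}n+q^{-1/2+o(1)}\Bigr)
=nP_j(s_0)+o\Bigl(\frac1{n\log q}\Bigr).
\end{equation}

\textbf{Step 2.} (Effect of one correlation) By symmetry,
$2P_1(s)+(n-2)P_3(s)=1$ and $P_3(0)=1/n$. Hence
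\[
P_1(s_0)-P_3(s_0)=\frac n2\{P_3(0)-P_3(s_0)\}=\frac n2\int_{s_0}^0P_3'(s)\,ds .
\]
By \eqref{eq:plackett}, with the third coordinate as leader,
$P_3'(s)=\int f_{\{1,2,3\}}(u\one)\Phi(u)^{n-3}du$. Restrict the integral to
$1/(2n)\le\bPhi(u)\le1/n$. There $0<u\le\sqrt{2\ell_n}$, $\phi(u)\gg1/n$ and
$\Phi(u)^{n-3}\gg1$, and Lemma~\ref{lem:cond}(a) gives
$f_{\{1,2,3\}}(u\one)\gg\phi(u)^3$. Thus $P_3'(s)\ge cn^{-3}$, and
$nP_1(s_0)-nP_3(s_0)\ge c/(n\log q)$. By \eqref{eq:onepair}, the residue $1$
leads more often than the nonresidue $a_3$. \qed

\section{Proofs for Section \ref{sec:places}}\label{app:places}

\subsection{Proof of Theorem \ref{thm:places}}

It suffices to treat sequences of races with $q\to\infty$ along which $n$ is
either constant or tends to infinity. If $n$ is constant, then $m\to0$ and
$R\to I$. So $p_k(m,R)\to(n-k)!/n!$, and the exponential factor tends to one. If
$n\to\infty$, Theorem~\ref{thm:gplaces} applies. In both cases $p_k(m,R)$ has
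the stated asymptotics and is $\gg_kn^{-k}\ge q^{-k}$. Corollary~\ref{cor:gar}
then gives $\delta_k\sim p_k(m,R)$. The last assertion follows from
Lemma~\ref{lem:arith}(b). \qed

\subsection{Proof of Theorem \ref{thm:all}}

Index the coordinates of $X$ by the reduced classes. For $\chi\ne\chi_0$ put
\[
W_\chi:=\sum_{i:\chi_i=\chi}\frac{U_i}{|\rho_i|}
+\sum_{i:\chi_i=\bar\chi}\frac{\overline{U_i}}{|\rho_i|}-1\{\chi^2=\chi_0\}.
\]
Then $W_{\bar\chi}=\overline{W_\chi}$, and variables belonging to different
conjugate pairs are independent. Since $c_q$ is the sum of the real nonprincipal
characters, the vector $\xi:=\sqrt{V/N}\,X$ satisfies
\[
\xi_a=N^{-1/2}\sum_{\chi\ne\chi_0}\chi(a)W_\chi,\qquad \xi\in\one^\perp,\qquad
|\xi|^2=\sum_{\chi\ne\chi_0}|W_\chi|^2 .
\]
Volumes and densities below refer to the hyperplane $\one^\perp$. Its unit ball
has volume $(N!)^{-1/2}e^{O(N)}$. Each ordering occupies a fraction $1/N!$ of
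the volume of any set that is invariant under permutations of the coordinates.

\textbf{Step 1.} (Densities) We claim that $W_\chi$ has a density, on $\R$ for
real $\chi$ and on $\mathbb C$ otherwise, which is at most $C$ everywhere and at
least $c/\log q$ on the unit ball.

The law of $W_\chi$ depends only on the primitive character inducing $\chi$. Let
$q^*$ be its conductor and $B:=\log q^*$. The variance of $W_\chi$ is $\asymp B$.
The characteristic function of $W_\chi-\E W_\chi$ is a product of Bessel factors
$J_0(|t|/|\rho|)$, or $J_0(2t/|\rho|)$ for real $\chi$. By \eqref{eq:RvM}, at
least $B+5$ of these factors have $|\rho|\le C$. Since
$|J_0(s)|\le\min\{e^{-c\min(s^2,1)},|s|^{-1/2}\}$, the characteristic function
is
\[
\ll e^{-cB\min(|t|^2,1)}(1+|t|)^{-5/2}.
\]
Fourier inversion gives a continuous density bounded by $C$.

The summands are bounded, so the standardized $W_\chi$ tends in law to a
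standard Gaussian variable as $q^*\to\infty$. By the last display, the
characteristic functions converge in $L^1$, and hence the densities converge
uniformly. This gives the lower bound when $q^*$ exceeds an absolute constant.
For each of the finitely many remaining primitive characters, the first five
summands have a continuous density. The rest of the series has full support,
because $\sum1/|\rho|=\infty$ and $\sum1/|\rho|^2<\infty$. So the density of
$W_\chi$ is continuous and everywhere positive, and the claim follows.

Consequently the density of $\xi$ is at most $C^N$ everywhere, and at least
$(c/\log q)^N$ on the unit ball.

\textbf{Step 2.} (Bounds for all orderings) Integrating over the unit ball shows
that every ordering has $\delta_N\ge(N!)^{-3/2}e^{-CN\log\log q}$. In the other
direction, Hoeffding's inequality gives $\E\exp(c|W_\chi|^2/\log q)\le2$. By
independence,
\[
\P\bigl(|\xi|^2>N(\log q)^3\bigr)\le2^Ne^{-cN(\log q)^2}\le1/N! .
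\]
The ball $|\xi|^2\le N(\log q)^3$ has volume $e^{O(N\log\log q)}$. Hence every
ordering has $\delta_N\le(N!)^{-1}e^{CN\log\log q}$. The densities sum to one,
so the largest is at least $1/N!$.

\textbf{Step 3.} (A rare ordering) Let $\chi$ be a real nonprincipal character.
Take an ordering in which all classes with $\chi(a)=1$ precede all classes with
$\chi(a)=-1$. Suppose that $\xi$ has this ordering, and let the number $\theta$
separate the two groups of coordinates. Then
\[
N|\theta|=\Bigl|\sum_a(\xi_a-\theta)\Bigr|\le\sum_a|\xi_a-\theta|
=\sum_a\chi(a)\xi_a=\sqrt N\,W_\chi ,
\]
and so $\sum_a|\xi_a|\le2\sqrt N\,W_\chi$.

We bound the tail of $W_\chi$ by splitting the zeros, as in \cite{RS}. By
\eqref{eq:RvM}, the zeros of height at most $q^3$ contribute at most
$C(\log q)^2$, whatever the values of the $U_i$. The others satisfy
$\sum|\rho|^{-2}\ll q^{-3}\log q$. By Hoeffding's inequality,
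$W_\chi\le M:=C(\log q)^2+1$ outside an event of probability $e^{-q^2}$.

Projection onto $N-1$ of the coordinates multiplies volume by $N^{-1/2}$. Thus
the permutation-invariant set $\{\xi\in\one^\perp:\sum_a|\xi_a|\le2M\sqrt N\}$
has volume at most
\[
\sqrt N\,\frac{(4M\sqrt N)^{N-1}}{(N-1)!}=(N!)^{-1/2}e^{O(N\log\log q)}.
\]
By Step 1, the chosen ordering has
$\delta_N\le(N!)^{-3/2}e^{CN\log\log q}+e^{-q^2}$, and the last term is
negligible. \qed

\end{document}
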